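\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hol}{\mathscr{O}_d}
\newcommand{\Sch}{\mathscr{L}_d}
\newcommand{\Her}{\mathscr{H}_d}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\mint}[2]{\overset{\curvearrowleft}{\int_{#1}^{#2}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}
\numberwithin{subsection}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\title[Canonical factorization and a free Hadamard theorem]{Canonical factorization in the free Hardy space and a free Hadamard theorem}
\author{Claude}
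\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A contractive analytic function without zeros in the unit disk is the exponential of a function with non-positive real part. In several non-commuting variables a zero-free function need not even have a square root. We prove that every non-zero function in the free Schur class is, up to a unimodular constant, a convergent ordered product of prime inner functions and multiplicative integrals of free Herglotz functions. No primes occur precisely when the function is invertible at every matrix point of the row ball. This gives the Harnack and Nevanlinna inequalities, with their classical constants at all matrix levels, and an intrinsic description of the free Nevanlinna class. We deduce a free Hadamard theorem: the zero-free non-commutative entire functions of exponential type are exactly the non-zero multiples of the Chen signatures of rectifiable paths in $\C^d$.
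\end{abstract}

\maketitle

\section{Introduction}

By theorems of Herglotz and F.~Riesz, a non-zero contractive analytic function in the unit disk $\D$ is the product of a Blaschke product and a function $e^{-h}$ with $\re h\geq 0$. Much of the theory of the Nevanlinna and Smirnov classes rests on this formula. It gives Harnack's lower bound for a zero-free denominator, and hence Nevanlinna's inequality between the maximum modulus and the characteristic. Applied in large disks, it gives Hadamard's theorem that a zero-free entire function of exponential type has the form $ce^{az}$.

In $d$ non-commuting variables the role of $H^2(\D)$ is played by the full Fock space $F^2_d$, whose elements are non-commutative (NC), or free, holomorphic functions on the ball of strict row contractions. Inner-outer factorization in this space is due to Popescu, Arias--Popescu and Davidson--Pitts \cite{Pop-multi,AP,DP}. Jury and Martin \cite{JM} studied the free Smirnov classes, the ratios of bounded free functions with outer denominator, in connection with closed operators commuting with the free shift. They also proposed a free Nevanlinna class, but did not develop it. With Shamovich they then split every inner function into a Blaschke factor and a singular factor \cite{JMS}. Kumar and Sampat \cite{KS} have recently described these factors through unitary realizations, and Augat, Martin and Shamovich \cite{AMS} have used the free Hardy space to show that the NC entire functions form a semifir.

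In these works the singular factor is identified by its pointwise invertibility or by a realization, and no counterpart of the formula $e^{-h}$ is obtained. There are two obstacles. A zero-free free function may have no logarithm (Remark \ref{nolog}). Also, the estimates that determinants provide at the level of $n\times n$ matrices deteriorate as $n$ grows. For general operator-valued functions of one variable the Harnack inequality is in fact false, as Lempert showed \cite{Lempert}.

In this paper we obtain a canonical factorization for the free Schur class (Theorem \ref{canonical}). For a contractive free function $F$ which is invertible at every matrix point of the ball, with $F(0)=e^{-m}>0$, it reads
$$ F=\mint{0}{m} e^{-H_t\,dt}, \qquad \re H_t\geq 0,\quad H_t(0)=1. $$
For a general $F$, prime inner factors are interleaved with the multiplicative integral. This is a free analogue of Potapov's theorem on matrix functions of one variable \cite{Potapov}. It follows that a zero-free contractive $F$ obeys
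$$ \|F(Z)^{-1}\|\leq |F(0)|^{-\frac{1+\|Z\|}{1-\|Z\|}}, $$
whatever the number of variables and the size of the matrices. We use this to prove Nevanlinna's inequality for free functions, to identify the free Nevanlinna class with the functions of bounded characteristic, and to bound the growth of free Smirnov functions (Section \ref{nevsec}).

Our main application concerns NC entire functions. The \emph{signature} of a Lipschitz path $\gamma:[0,1]\to\C^d$ is Chen's series of iterated integrals \cite{Chen},
\begin{equation}\label{sig}
S(\gamma):=1+\sum_{n\geq1}\ \sum_{j_1,\dots,j_n} z_{j_1}\cdots z_{j_n}\int_{0<t_1<\dots<t_n<1}\gamma_{j_1}'(t_1)\cdots\gamma_{j_n}'(t_n)\,dt .
\end{equation}
We prove in Theorem \ref{hadamard} that \emph{an NC entire function $f$ with $f(0)=1$ is zero-free and of exponential type at most $\tau$ if and only if it is the signature of a path of length at most $\tau$}. When $d=1$ this is the formula $f=e^{az}$. No algebraic condition is imposed on $f$. The shuffle relations among its coefficients, which say that the formal logarithm of $f$ is a Lie series \cite{Ree}, are forced by the growth of $f$ and the absence of zeros. As consequences, an NC entire function of exponential type is determined by the ideal it generates up to a constant and a signature, and the little Picard theorem holds for NC entire functions of order at most one.

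The key step is to show that a zero-free Schur function can be split into two Schur factors with equal values at the origin. In place of a square root we use Popescu's factorization of the Toeplitz operators on the segment from $I$ to $F^*F$. We then differentiate along a maximal chain of divisors, a method borrowed from the theory of triangular models \cite{Potapov,Brodskii}. In a large ball a normalized Herglotz function is nearly affine on bounded sets, and this is how paths arise in the limit. Our factorizations are not unique in general, and we do not classify the zero-free entire functions that grow faster than exponential type.

\section{Preliminaries}

The number of variables $d\geq1$ is finite, and inner products are linear in the second argument. For $0\leq r<1$ we write
$$ c_r:=\frac{1+r}{1-r}. $$

\subsection{The full Fock space}
Let $F=\sum_\alpha F_\alpha z^\alpha$ be a formal power series with complex coefficients in non-commuting variables $z_1,\dots,z_d$. Here $\alpha=j_1\cdots j_n$ runs over the words in $d$ letters, $|\alpha|=n$, and $z^\alpha=z_{j_1}\cdots z_{j_n}$. We write $F(0)$ for the constant term, $F^{(n)}$ for the homogeneous part of degree $n$, and $\|F\|_2$ for the $\ell^2$ norm of the coefficients. This norm is multiplicative on homogeneous polynomials. The \emph{valuation} of $F\neq0$ is the least $n$ with $F^{(n)}\neq0$. It is additive on products, and $F$ has a formal inverse exactly when $F(0)\neq 0$.

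The Fock space $F^2_d$ consists of the series with $\|F\|_2<\infty$. The left free shift $L=(L_1,\dots,L_d)$ acts on it by $L_jx=z_jx$.

\subsection{Free holomorphic functions}
We refer to \cite{Pop-holo,DP,JMS} for the facts in this subsection. For a $d$-tuple $Z$ of operators put $\|Z\|:=\|\sum_j Z_jZ_j^*\|^{1/2}$. Then $\|F^{(n)}(Z)\|\leq\|F^{(n)}\|_2\|Z\|^n$. For $0<R\leq\infty$, let $\Hol(R)$ be the algebra of series with $\sum_n r^n\|F^{(n)}\|_2<\infty$ for all $r<R$. Elements of $\Hol(\infty)$ are called \emph{entire}. For $F\in\Hol(R)$ and $r<R$ set
$$ M(r,F):=\|F(rL)\|=\sup_{\|Z\|\leq r}\|F(Z)\|, $$
where the supremum is over tuples of matrices of all finite sizes. We have
\begin{equation}\label{cauchy}
\max_n r^n\|F^{(n)}\|_2\leq\|F(rz)\|_2\leq M(r,F)\leq\sum_n r^n\|F^{(n)}\|_2 .
\end{equation}
A \emph{zero} of $F\in\Hol(R)$ is a tuple of finite matrices $Z$ with $\|Z\|<R$ and $\det F(Z)=0$. If there are none, $F$ is \emph{zero-free}.

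The bounded functions in $\Hol(1)$ form the algebra $L^\infty_d$ of left multipliers of $F^2_d$, with $\|F\|=\sup_{r<1}M(r,F)$. We identify $F\in L^\infty_d$ with the operator of left multiplication by $F$. These are exactly the bounded operators which commute with right multiplication by each $z_j$. The \emph{Schur class} $\Sch$ is the closed unit ball of $L^\infty_d$. It is compact and metrizable under coefficientwise convergence, and multiplication is jointly continuous. By \eqref{cauchy}, a sequence that converges in $\Sch$ converges in each norm $M(r,\cdot)$, $r<1$. If $F\in\Sch$ and $|F(0)|=1$, then $F$ is constant.

A multiplier is \emph{inner} if it is an isometry and \emph{outer} if it has dense range. Every non-zero multiplier is a product $\Theta O$ with $\Theta$ inner and $O$ outer \cite{AP,DP}. Outer multipliers are zero-free \cite[Lemma 3.2]{JM}.

The next lemma is a case of Popescu's factorization theorem for multi-Toeplitz operators \cite{Pop-multi}. Its proof uses the wandering vector that also appears in \cite[Section 4]{JM}.

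\begin{lemma}\label{spectral}
Let $T=\Phi_1^*\Phi_1+\Phi_2^*\Phi_2$ be invertible, where $\Phi_1,\Phi_2\in L^\infty_d$. Then $T=C^*C$ with $C$ invertible in $L^\infty_d$, $C(0)>0$, and
$$ C(0)^2=\ip{1}{T^{-1}1}^{-1}=\min\{\ip{x}{Tx} : x\in F^2_d,\ x(0)=1\}. $$
\end{lemma}

\begin{proof}
The equivalent inner product $[x,y]:=\ip{x}{Ty}$ satisfies $[xz_j,yz_k]=\delta_{jk}[x,y]$. Put $\kappa:=\ip{1}{T^{-1}1}$ and $w:=\kappa^{-1/2}T^{-1}1$. Then $[w,x]=\kappa^{-1/2}x(0)$ and $w(0)=\kappa^{1/2}$. Cancelling terminal letters shows that the vectors $wz^\alpha$ are orthonormal for $[\cdot,\cdot]$. They are complete: if $x\neq0$ has valuation $n$, the same cancellation gives $[wz^\alpha,x]=\kappa^{-1/2}x_\alpha$ for $|\alpha|=n$.

Thus $z^\alpha\mapsto wz^\alpha$ extends to a bounded invertible operator $A$ with $A^*TA=I$. Both $A$ and $C:=A^{-1}$ commute with right multiplication by the $z_j$, so they are multipliers, and $C(0)=\kappa^{-1/2}$. Finally, $C$ maps $\{x: x(0)=1\}$ onto $\{y:y(0)=C(0)\}$, which gives the minimum.
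\end{proof}

\subsection{Herglotz functions and multiplicative integrals}
Let $\Her$ be the set of $H\in\Hol(1)$ with $H(0)=1$ and $\re H(rL)\geq0$ for all $r<1$. We need the standard estimates (compare \cite{Pop-holo2})
\begin{equation}\label{herglotz}
\|H^{(n)}\|_2\leq2,\qquad \|H(rL)\|\leq c_r,\qquad \re H(rL)\geq c_r^{-1}I .
\end{equation}
For the first, compress $\re H(rL)$ to the span of $1$ and a homogeneous unit vector $p$ of degree $n\geq1$. This gives a positive $2\times2$ matrix with diagonal entries $1$ and an off-diagonal entry $\frac12r^n\ip{p}{H^{(n)}}$. The second estimate follows by summation. The third is the classical Harnack inequality for $\lambda\mapsto\re\ip{x}{H(\lambda L)x}$, which is non-negative in $\D$ because $\lambda L$ is unitarily equivalent to $|\lambda|L$. By the first estimate and \eqref{cauchy}, $\Her$ is closed under coefficientwise limits.

A \emph{Herglotz family} on a measurable set $E\subseteq\mathbb{R}$ is a map $t\mapsto H_t\in\Her$ with measurable coefficients. We always put $H_t:=0$ for $t\notin E$. For each $r<1$ the map $t\mapsto H_t(rL)$ is bounded and Bochner measurable, so the equation
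$$ \frac{\partial}{\partial t}V(t,a)=-H_tV(t,a),\qquad V(a,a)=1, $$
evaluated at $rL$, has a unique absolutely continuous solution in the Banach algebra $L^\infty_d$. The solution is invertible and is given by Picard iteration. These solutions are therefore the values at $rL$ of a single invertible element of $\Hol(1)$, the \emph{multiplicative integral}
$$ V(b,a)=:\mint{a}{b}e^{-H_t\,dt}. $$
As usual, $\frac{\partial}{\partial t}V(b,t)=V(b,t)H_t$ almost everywhere.

\begin{lemma}\label{ode}
Let $\mu$ be the measure of $E\cap[a,b]$ and $V:=V(b,a)$. Then $V\in\Sch$, $V(0)=e^{-\mu}$, and
$$ M(r,V)\leq e^{-\mu/c_r},\qquad M(r,V^{-1})\leq e^{c_r\mu}\qquad(r<1). $$
\end{lemma}

\begin{proof}
The constant term solves a scalar equation. For $x\in F^2_d$ let $x_t:=V(t,a)(rL)x$. Then $\frac{d}{dt}\|x_t\|^2=-2\re\ip{x_t}{H_t(rL)x_t}$. This vanishes off $E$, and on $E$ it lies between $-2c_r\|x_t\|^2$ and $-2c_r^{-1}\|x_t\|^2$ by \eqref{herglotz}. Now integrate.
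\end{proof}

\section{Zero-free functions}

Our definition of a zero involves only finite matrices, whereas \cite{JMS,KS} also allow operator points. We first show that the absence of matrix zeros already implies invertibility in $\Hol(R)$. For polynomials this follows from \cite{JMS,JMS-rat}. The idea of testing a realization against its own adjoint comes from the rational theory in \cite{JMS-rat}.

\begin{prop}\label{units}
A function $F\in\Hol(R)$ is zero-free if and only if it is invertible in $\Hol(R)$.
\end{prop}

\begin{proof}
An invertible element is clearly zero-free. For the converse, replace $F$ by $F(rz)/F(0)$ with $r<R$. It suffices to show that if $F\in F^2_d$, $F(0)=1$, and the formal inverse $G$ of $F$ is not in $\Hol(1)$, then $F$ has a zero.

For $d$-tuples $A,B$ of operators on $F^2_d$ and a bounded operator $Y$ put
$$ \Phi_{B,A}(Y):=\sum_j B_j^*YA_j,\qquad \varrho(A):=\lim_n\Big\|\sum_{|\alpha|=n}(A^\alpha)^*A^\alpha\Big\|^{1/2n}. $$
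The spectral radius of $\Phi_{B,A}$ is at most $\varrho(B)\varrho(A)$, with equality when $B=A$. In particular $\varrho$ is upper semicontinuous. Let
$$ S_j:=L_j^*,\qquad A_jx:=L_j^*\big(x-x(0)F\big). $$
Then $\varrho(S)=1$, and $xG=x(0)+\sum_jz_j(A_jx)G$. Iterating gives $G_{j_1\cdots j_n}=(A_{j_n}\cdots A_{j_1}1)(0)$. Since $G\notin\Hol(1)$, we conclude that $\varrho:=\varrho(A)>1$.

Each $A^\alpha-S^\alpha$ has finite rank, and hence so does the linear map
$$ \big(\Phi_{A,A}^n-\Phi_{A,S}^n-\Phi_{S,A}^n+\Phi_{S,S}^n\big)(Y)=\sum_{|\alpha|=n}(A^\alpha-S^\alpha)^*Y(A^\alpha-S^\alpha). $$
The essential spectral radius of $\Phi_{A,A}$ is therefore at most $\varrho<\varrho^2$. So $\Phi_{A,A}$ has an isolated eigenvalue of modulus $\varrho^2$ and of finite algebraic multiplicity. Define $B$ in the same way as $A$, with $F$ replaced by its Taylor polynomial of degree $N$. Then $B\to A$ in norm as $N\to\infty$. By continuity of Riesz projections and semicontinuity of $\varrho$, for large $N$ there are $\mu\in\C$ and $Y\neq0$ with
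$$ \Phi_{B,A}(Y)=\mu Y,\qquad |\mu|>\varrho^{3/2}>\varrho(B). $$

Let $\mathcal{P}$ be the finite-dimensional space of polynomials of degree at most $N$, and $P:F^2_d\to\mathcal{P}$ the orthogonal projection. The space $\mathcal P$ is invariant for each $B_j$ and contains the range of $B_j-S_j$. If $PY=0$, then $\Phi_{S,A}(Y)=\Phi_{B,A}(Y)=\mu Y$, which is impossible since $|\mu|>\varrho$. Thus $PY\neq0$, and the matrices $X_j:=\mu^{-1}(B_j|_{\mathcal P})^*$ satisfy $PY=\sum_jX_jPYA_j$.

Since $|\mu|>\varrho(B)$, the sum $W:=\sum_\alpha X^\alpha(X^\alpha)^*\geq I$ converges. Put $Z_j:=W^{-1/2}X_jW^{1/2}$ and $Y_0:=W^{-1/2}PY\neq0$. Then $\sum_jZ_jZ_j^*=I-W^{-1}$, so $\|Z\|<1$, and
\begin{equation}\label{fixed}
Y_0=\sum_jZ_jY_0A_j .
\end{equation}
With $v:=-\sum_jZ_jY_0L_j^*F$, this says that $Y_0x=x(0)v+\sum_jZ_jY_0L_j^*x$. After $n$ iterations the remainder has norm at most $\|Z\|^n\|Y_0\|\|x\|_2$. Hence $Y_0x=x(Z)v$ for all $x\in F^2_d$, and in particular $v\neq0$. Finally $A_jF=0$ for every $j$, so \eqref{fixed} gives $F(Z)v=Y_0F=0$.
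\end{proof}

\begin{remark}\label{nolog}
For $d\geq2$ the bounded zero-free function $f=e^{3z_1}e^{3z_2}$ has no square root in $\Hol(1)$, and hence no logarithm. Take $Z=\frac23(E_{12},-E_{21},0,\dots,0)$, with $2\times2$ matrix units. Then
$$ f(Z)=\begin{pmatrix}-3&2\\-2&1\end{pmatrix},\qquad \det f(\lambda Z)\equiv1. $$
If $f=g^2$, continuity in $\lambda$ gives $\det g(Z)=1$, so $(\tr g(Z))^2=\tr f(Z)+2=0$. By the Cayley--Hamilton theorem $f(Z)=g(Z)^2=-I$, which is false.
\end{remark}

The following proposition is our substitute for the square root.

\begin{prop}\label{split}
Let $F\in\Sch$ be zero-free with $F(0)>0$. Then $F=GC$ for some $G,C\in\Sch$ with $G(0)=C(0)=F(0)^{1/2}$.
\end{prop}

\begin{proof}
Fix $r<1$. By Proposition \ref{units}, $\Phi:=F(rL)$ is an invertible contraction. For $0\leq s\leq1$ let
$$ T_s:=(1-s)I+s\Phi^*\Phi,\qquad\text{so that}\qquad \Phi^*\Phi\leq T_s\leq I. $$
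Factor $T_s=C_s^*C_s$ as in Lemma \ref{spectral}. The two inequalities say that $\Phi C_s^{-1}$ and $C_s$ belong to $\Sch$. The number $C_s(0)=\ip{1}{T_s^{-1}1}^{-1/2}$ is continuous in $s$. It equals $1$ at $s=0$, and it equals $F(0)$ at $s=1$ because $\Phi^*1=F(0)1$. For some $s$ it equals $F(0)^{1/2}$, and this gives the required factorization of $F(rz)$. Let $r\to1$ and use the compactness of $\Sch$.
\end{proof}

\section{Factorization for the free Schur class}

\begin{defn}
A non-constant $P\in\Sch$ is \emph{prime} if, whenever $P=GC$ with $G,C\in\Sch$, one of the two factors is a unimodular constant.
\end{defn}

For $d=1$ the primes are the M\"obius transformations of $\D$. In several variables they need not be rational; see \cite[Section 7]{KS}.

\begin{lemma}\label{primes}
A prime $P$ has a zero and is inner. Moreover, it is not the product of two non-invertible elements of $\Hol(1)$.
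\end{lemma}

\begin{proof}
Since $|P(0)|<1$, Proposition \ref{split}, applied to a unimodular multiple of $P$, shows that $P$ has a zero. Write $P=\Theta O$ with $\Theta$ inner and $O\in\Sch$ outer. As $O$ is zero-free, $\Theta$ is not constant. So $O$ is a unimodular constant.

Suppose that $P=fg$ with $f,g\in\Hol(1)$ non-invertible. By Proposition \ref{units} they have zeros $X$ and $Y$, respectively. For $\max(\|X\|,\|Y\|)<r<1$ take an inner-outer factorization $f(rz)=\Theta_rO_r$, and put $G_r:=O_r\,g(rz)$. Then $P(rz)=\Theta_rG_r$, and $G_r\in\Sch$ since $\Theta_r$ is an isometry. Also $\det\Theta_r(X/r)=0=\det G_r(Y/r)$. Passing to a limit as $r\to1$ writes $P$ as a product of two Schur functions that both have zeros, a contradiction.
\end{proof}

We first remove the zero at the origin.

\begin{lemma}\label{origin}
Every non-zero $F\in\Sch$ is a finite product of primes that vanish at $0$ and Schur functions that do not vanish at $0$.
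\end{lemma}

\begin{proof}
By induction on the valuation we may assume that $F(0)=0$ and that $F$ is not a product of two Schur functions which both vanish at $0$. The triples $(G,P,C)$ in $\Sch$ with $F=GPC$ and $P(0)=0$ form a non-empty compact set, on which $G(0)C(0)\neq0$. Choose a triple that minimizes $|G(0)C(0)|$. Suppose $P=P_1P_2$ in $\Sch$. If $P_2(0)=0$, then $(GP_1,P_2,C)$ is another such triple, so $|P_1(0)|=1$. Otherwise $P_1(0)=0$, and in the same way $|P_2(0)|=1$. Thus $P$ is prime.
\end{proof}

It remains to treat functions with $F(0)>0$. If $E\subseteq[0,m]$ is closed and contains $0$ and $m$, we call the components $I=(a,b)$ of $[0,m]\setminus E$ its \emph{gaps}. We write $|\cdot|$ for Lebesgue measure.

\begin{thm}[Canonical factorization]\label{canonical}
Let $F\in\Sch$ with $F(0)=e^{-m}$, $0\leq m<\infty$. There exist a closed set $E\subseteq[0,m]$ containing $0$ and $m$, a Herglotz family $(H_t)$ on $E$, and for each gap $I$ a prime inner function $P_I$ with $P_I(0)=e^{-|I|}$, with the following property. For a finite set $\mathcal J$ of gaps $I_i=(a_i,b_i)$, $a_1<\dots<a_k$, put
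$$ F_{\mathcal J}:=\Big(\mint{b_k}{m}e^{-H_t\,dt}\Big)P_{I_k}\Big(\mint{b_{k-1}}{a_k}e^{-H_t\,dt}\Big)\cdots P_{I_1}\Big(\mint{0}{a_1}e^{-H_t\,dt}\Big). $$
Then
$$ M(r,F-F_{\mathcal J})\leq c_r\sum_{I\notin\mathcal J}|I|\qquad(r<1). $$
In particular $F_{\mathcal J}\to F$, uniformly on each smaller ball, as $\mathcal J$ exhausts the gaps.
\end{thm}

\begin{proof}
For $C,C'\in\Sch$ with positive constant terms, write $C\preceq C'$ if $C'=GC$ for some $G\in\Sch$. In that case $C'(0)\leq C(0)$, with equality only if $C=C'$. So $\preceq$ is a partial order. By compactness of $\Sch$, the set $\mathcal D:=\{C: C\preceq F\}$ is compact and $\preceq$ is a closed relation on it.

Choose a maximal chain in $\mathcal D$. It contains $1$ and $F$, and it is compact because the closure of a chain is a chain. The continuous map $C\mapsto-\log C(0)$ is an order isomorphism of this chain onto a closed set $E\subseteq[0,m]$. Denote its inverse by $t\mapsto U_t$. Thus $U_0=1$, $U_m=F$, and for $s<t$ in $E$,
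$$ U_t=G_{t,s}U_s,\qquad G_{t,s}\in\Sch,\quad G_{t,s}(0)=e^{-(t-s)}. $$

For a gap $I=(a,b)$ put $P_I:=G_{b,a}$. Suppose $P_I=GC$ in $\Sch$ with neither factor a unimodular constant. We may take $C(0)>0$. Then $CU_a$ lies strictly between $U_a$ and $U_b$ and could be added to the chain. So there is no such factorization. In particular $P_I$ is not constant, and it is prime. By Lemma \ref{primes} it is inner.

For $s<t$ in $E$ the function $1-G_{t,s}$ has non-negative real part, so
\begin{equation}\label{increment}
U_t-U_s=-\big(1-e^{-(t-s)}\big)H_{t,s}U_s,\qquad H_{t,s}:=\frac{1-G_{t,s}}{1-e^{-(t-s)}}\in\Her .
\end{equation}
By \eqref{herglotz}, $M(r,U_t-U_s)\leq c_r(t-s)$. Extend $U$ to $[0,m]$ by affine interpolation across the gaps. The estimate persists, so every coefficient of $U_t$ is a Lipschitz function of $t$. At almost every $t\in E$ all these coefficients are differentiable and $t$ is a limit from the right of points of $E$. At such a point, \eqref{increment} shows that the formal series
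$$ H_t:=-U_t'\,U_t^{-1} $$
is a coefficientwise limit of elements of $\Her$, and so lies in $\Her$. Its coefficients are measurable in $t$. Put $H_t:=1$ at the remaining points of $E$, and let $V$ be the multiplicative integral of this family.

Let $s\leq t$ be points of $E$. The coefficients of $u\mapsto V(t,u)U_u$ are Lipschitz, with derivative $V(t,u)(H_uU_u+U_u')$. This derivative vanishes almost everywhere on $E$. On a gap it equals $V(t,u)U_u'$, whose norm $M(r,\cdot)$ is at most $c_r$. Therefore
$$ M\big(r,\,U_t-V(t,s)U_s\big)\leq c_r\,\big|[s,t]\setminus E\big|. $$
Apply this successively to $[0,a_1],[b_1,a_2],\dots,[b_k,m]$, using $U_{b_i}=P_{I_i}U_{a_i}$ in between. All factors are contractive, so the errors add, and the theorem follows.
\end{proof}

\begin{cor}\label{potapov}
A function $F\in\Sch$ is zero-free if and only if
$$ F=\zeta\mint{0}{m}e^{-H_t\,dt} $$
for a unimodular constant $\zeta$ and a Herglotz family on some interval $[0,m]$. In that case $m=-\log|F(0)|$. In particular every singular inner function, and every outer Schur function, has this form.
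\end{cor}

\begin{proof}
Multiplicative integrals are invertible in $\Hol(1)$. Conversely, let $F$ be zero-free and normalize it so that $F(0)>0$. A gap $I=(a,b)$ in the proof of Theorem \ref{canonical} would give $F=GP_IU_a$ with $G\in\Sch$, and $P_I$ has a zero by Lemma \ref{primes}. So there are no gaps.
\end{proof}

Lemma \ref{ode} now gives:

\begin{cor}[Harnack inequality]\label{harnack}
If $F\in\Sch$ is zero-free and $\|Z\|\leq r<1$, then
$$ \|F(Z)\|\leq|F(0)|^{\frac{1-r}{1+r}}\qquad\text{and}\qquad\|F(Z)^{-1}\|\leq|F(0)|^{-\frac{1+r}{1-r}}. $$
\end{cor}

Both bounds are attained, at scalar points, by $\exp\big(-m(1+z_1)(1-z_1)^{-1}\big)$. The outer functions can be recognized among the zero-free ones as follows.

\begin{cor}\label{outer}
A function $F\in\Sch$ is outer if and only if, for every $\epsilon>0$, one can write $F=GC$ where $C$ is invertible in $L^\infty_d$ and $G$ is a multiplicative integral over an interval of length less than $\epsilon$.
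\end{cor}

\begin{proof}
Let $F$ be outer. For $0<\delta<1$ factor $\delta I+(1-\delta)F^*F=C_\delta^*C_\delta$ by Lemma \ref{spectral}. Then $FC_\delta^{-1}$ is a zero-free Schur function. Choose $x_n\in F^2_d$ with $Fx_n\to F(0)1$. Then $x_n(0)\to1$, so $\inf\{\|Fx\|_2:x(0)=1\}=|F(0)|$. The extremal formula in Lemma \ref{spectral} gives $C_\delta(0)\to|F(0)|$ as $\delta\to0$. Now apply Corollary \ref{potapov} to $FC_\delta^{-1}$.

Conversely, if $F=GC$ as stated, then $F$ and $G$ have the same inner factor $\Theta$, and $|\Theta(0)|\geq G(0)>e^{-\epsilon}$. As $\epsilon$ is arbitrary, $\Theta$ is constant.
\end{proof}

\section{The free Nevanlinna class}\label{nevsec}

Following \cite{JM}, the left free Smirnov class consists of the functions $BA^{-1}$ with $A,B\in L^\infty_d$ and $A$ outer. We consider only multiplication operators on their maximal domains, and use no results about more general operators commuting with the free shift. The right-handed versions of the statements below are obtained by reversing words.

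\begin{defn}
For $F\in\Hol(R_0)$ and $r<R_0$, the \emph{characteristic} of $F$ is
$$ T(r,F):=\tfrac12\log\min\big\{\|x\|_2^2+\|F(rL)x\|_2^2 : x\in F^2_d,\ x(0)=1\big\}. $$
\end{defn}

This is an instance of Popescu's prediction entropy \cite{Pop-entropy}. When $d=1$, Szeg\H{o}'s theorem identifies it with the mean of $\log\sqrt{1+|F|^2}$ over the circle of radius $r$.

\begin{thm}[Nevanlinna inequality]\label{nevineq}
For $F\in\Hol(R_0)$ and $r<R<R_0$,
$$ \log M(r,F)\leq\frac{R+r}{R-r}\,T(R,F). $$
\end{thm}

\begin{proof}
Factor $I+F(RL)^*F(RL)=C^*C$ by Lemma \ref{spectral}, and put $A_R:=C^{-1}$ and $B_R:=F(RL)A_R$. Then $A_R^*A_R+B_R^*B_R=I$, so
\begin{equation}\label{pair}
F(Rz)=B_RA_R^{-1},\qquad A_R,B_R\in\Sch,\qquad A_R(0)=e^{-T(R,F)} .
\end{equation}
Apply Corollary \ref{harnack} to the zero-free function $A_R$ at radius $r/R$.
\end{proof}

\begin{remark}\label{cancel}
Suppose $Fx=y$ for formal series with $x\neq0$. Choose a shortest word $\alpha$ with $x_\alpha\neq0$, and define $\tilde x_\beta:=x_{\beta\alpha}/x_\alpha$ and $\tilde y_\beta:=y_{\beta\alpha}/x_\alpha$. Every word occurring in $x$ has length at least $|\alpha|$. Comparing the terms that end in $\alpha$ therefore gives $F\tilde x=\tilde y$, with $\tilde x(0)=1$. This is the locality of multiplication operators used in \cite[Section 3]{JM}.
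\end{remark}

\begin{thm}\label{nevclass}
For $F\in\Hol(1)$ the following are equivalent:
\begin{enumerate}
\item $Fx\in F^2_d$ for some non-zero $x\in F^2_d$.
\item $T(F):=\sup_{r<1}T(r,F)<\infty$.
\item $F=BA^{-1}$, where $B\in\Sch$ and $A$ is a multiplicative integral of a Herglotz family.
\end{enumerate}
If they hold, then $\log M(r,F)\leq c_rT(F)$. If $F$ is in the left free Smirnov class, then $(1-r)\log^+M(r,F)\to0$ as $r\to1$.
\end{thm}

\begin{proof}
Assume (1). By Remark \ref{cancel} we may take $x(0)=1$. Testing with $x(rz)$ gives $e^{2T(r,F)}\leq\|x\|_2^2+\|Fx\|_2^2$, which is (2).

Assume (2). Let $(A,B)$ be a limit point of the pairs $(A_R,B_R)$ in \eqref{pair} as $R\to1$. Then $FA=B$ and $A(0)>0$. By Corollary \ref{harnack}, the matrices $A_R(Z)$ with $\|Z\|\leq r$ are bounded below by $e^{-c_rT(F)}$. So $A$ is zero-free, and Corollary \ref{potapov} gives (3). If (3) holds, then $x=A$ satisfies (1).

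The first growth estimate follows from Theorem \ref{nevineq}. For the second, let $F=BA^{-1}$ with $B$ bounded and $A\in\Sch$ outer. Write $A=GC$ as in Corollary \ref{outer}. By Lemma \ref{ode}, $M(r,F)\leq\|B\|\|C^{-1}\|e^{\epsilon c_r}$, and $\epsilon$ is arbitrary.
\end{proof}

Thus these functions deserve to be called the left free Nevanlinna class. Condition (1) holds whenever $FA=B$ with $A\neq0$ and $B$ bounded. Condition (3), together with Lemma \ref{origin} and Theorem \ref{canonical} for the numerator, gives their canonical factorization.

\section{Entire functions of exponential type}

The \emph{exponential type} of a non-zero entire function $f$ is
$$ \tau(f):=\limsup_{r\to\infty}\frac{\log M(r,f)}{r}=\limsup_{n\to\infty}\big(n!\,\|f^{(n)}\|_2\big)^{1/n}. $$
The second equality follows from \eqref{cauchy} and the classical formula for the type of $\sum_n\|f^{(n)}\|_2\lambda^n$. We say that $f$ has \emph{order at most one} if $\log M(r,f)=O(r^{1+\epsilon})$ for every $\epsilon>0$.

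Rectifiable paths will be parametrized as Lipschitz maps on $[0,1]$. This does not affect the signature \eqref{sig}. If $\gamma$ has Euclidean length $\ell$, then $\|S(\gamma)^{(n)}\|_2\leq\ell^n/n!$. Also $S(\gamma)(Z)$ is the value at $t=1$ of the solution of $W'=W\sum_j\gamma_j'Z_j$, $W(0)=I$, and so is invertible. Hence
\begin{equation}\label{easy}
S(\gamma)\text{ is entire and zero-free, and }\ M(r,S(\gamma))\leq e^{\ell r}.
\end{equation}

Given words $\alpha,\beta$ with $|\alpha|=k$ and positions $1\leq p_1<\dots<p_k\leq|\alpha|+|\beta|$, let $\omega(\alpha,\beta,p)$ be the word that spells $\alpha$ in the positions $p$ and $\beta$ in the others. A series $f$ with $f(0)=1$ is \emph{group-like} if it satisfies the shuffle relations
\begin{equation}\label{shuffle}
f_\alpha f_\beta=\sum_{p_1<\dots<p_k}f_{\omega(\alpha,\beta,p)}\qquad\text{for all }\alpha,\beta .
\end{equation}
Equivalently, $\alpha\mapsto f_\alpha$ defines a character of the shuffle algebra. Signatures are group-like \cite{Ree}, as one sees by triangulating a product of two simplices.

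\begin{lemma}\label{approx}
Let $f$ be entire and zero-free with $f(0)=1$. Let $R>0$ and $m:=\log M(R,f)$. There is a path $\gamma_R$ with $|\gamma_R'|\leq2m/R$ almost everywhere such that
$$ \big\|f^{(n)}-S(\gamma_R)^{(n)}\big\|_2\leq\frac1{R^n}\sum_{l=1}^{n-1}\binom{n-1}{l-1}\frac{(2m)^l}{l!}\qquad(n\geq1). $$
\end{lemma}

\begin{proof}
The function $e^{-m}f(Rz)$ is a zero-free Schur function with constant term $e^{-m}$. By Corollary \ref{potapov} it equals $V(m,0)$ for a Herglotz family on $[0,m]$. For $0\leq s\leq1$ put
$$ W_s(z):=e^{ms}\,V(ms,0)(z/R),\qquad K_s(z):=m\big(1-H_{ms}(z/R)\big). $$
Then $W_0=1$, $W_1=f$ and $W_s'=K_sW_s$. The series $K_s$ has no constant term, and $\|K_s^{(n)}\|_2\leq2mR^{-n}$ by \eqref{herglotz}. Picard iteration gives
$$ f^{(n)}=\sum_{l=1}^n\ \sum_{\substack{n_1+\dots+n_l=n\\ n_i\geq1}}\ \int_{1>s_1>\dots>s_l>0}K_{s_1}^{(n_1)}\cdots K_{s_l}^{(n_l)}\,ds . $$
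Define $\gamma_R$ by $\sum_j(\gamma_R)_j'(t)z_j=K_{1-t}^{(1)}$. The term with $l=n$ is $S(\gamma_R)^{(n)}$. For each $l<n$ there are $\binom{n-1}{l-1}$ terms, each of norm at most $(2m)^lR^{-n}/l!$.
\end{proof}

\begin{thm}[Free Hadamard theorem]\label{hadamard}
Let $f$ be entire with $f(0)=1$. The following are equivalent:
\begin{enumerate}
\item $f$ is zero-free and $\liminf_{r\to\infty}r^{-1}\log M(r,f)<\infty$.
\item $f=S(\gamma)$ for a rectifiable path $\gamma$ in $\C^d$.
\end{enumerate}
In this case $\tau(f)$ is finite and is the least length of a path with signature $f$.
\end{thm}

\begin{proof}
By \eqref{easy}, (2) implies (1), and every path with signature $f$ has length at least $\tau(f)$.

Assume (1), and let $\sigma$ be the lower limit. Choose $R_k\to\infty$ with $R_k^{-1}\log M(R_k,f)\to\sigma$, and let $\gamma_k:=\gamma_{R_k}$ be as in Lemma \ref{approx}. For fixed $n$ the error in that lemma is $O(1/R_k)$, so $S(\gamma_k)\to f$ coefficientwise. The derivatives $\gamma_k'$ are uniformly bounded. After passing to a subsequence they converge weakly in $L^2([0,1];\C^d)$ to the derivative of a path $\gamma$ with $|\gamma'|\leq2\sigma$. The tensor powers $(\gamma_k')^{\otimes n}$ then converge weakly to $(\gamma')^{\otimes n}$, since they are bounded and converge when tested against elementary tensors. Testing against the indicator of the simplex gives $S(\gamma_k)\to S(\gamma)$ coefficientwise. Hence $f=S(\gamma)$, and $\gamma$ has length at most $2\sigma$.

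This proves (2), and it proves the last assertion when $\tau(f)=0$. If $\tau(f)>0$, we now know that $f$ is group-like and that $\tau(f)\leq2\sigma$. Proposition \ref{length} in the appendix then supplies a path of length at most $\tau(f)$.
\end{proof}

In one variable, Hadamard's theorem also says that a function of exponential type is determined by its zeros up to a factor $ce^{az}$. The free version reads as follows.

\begin{cor}\label{divisor}
Let $f,g$ be non-zero entire functions of finite exponential type, and suppose $f=hg$ with $h$ entire. Then $h$ has finite exponential type. If $f$ and $g$ generate the same left ideal of $\Hol(\infty)$, then
$$ f=c\,S(\gamma)\,g $$
for a constant $c\neq0$ and a rectifiable path $\gamma$. If in addition $\tau(f)=\tau(g)=0$, then $f=cg$.
\end{cor}

\begin{proof}
By Remark \ref{cancel}, $\tilde f=h\tilde g$ with $\tilde g(0)=1$. The coefficient formula for the type shows that $\tau(\tilde f)\leq\tau(f)$ and $\tau(\tilde g)\leq\tau(g)$. Use $\tilde g(2rz)$ as a test vector in the definition of $T(2r,h)$. Theorem \ref{nevineq} gives
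$$ \log M(r,h)\leq3T(2r,h)\leq3\log\big(M(2r,\tilde f)+M(2r,\tilde g)\big). $$
So $\tau(h)\leq6\max(\tau(f),\tau(g))$. If the two ideals coincide, then $h$ is invertible, because $\Hol(\infty)$ has no zero divisors. Now apply Theorem \ref{hadamard} to $h/h(0)$.
\end{proof}

Say that $f$ \emph{omits} $a\in\C$ if $a$ is not an eigenvalue of $f(Z)$ for any tuple of matrices $Z$.

\begin{cor}\label{picard}
Let $f$ be a non-constant entire function of order at most one.
\begin{enumerate}
\item If $f$ is zero-free, then $f/f(0)$ is group-like.
\item $f$ omits at most one value, and it omits none if $\tau(f)=0$.
\end{enumerate}
\end{cor}

\begin{proof}
For a function of order at most one, the error in Lemma \ref{approx} tends to zero as $R\to\infty$, for each fixed $n$. The relations \eqref{shuffle} pass to coefficientwise limits, and (1) follows.

If $f$ omitted two values $a\neq b$, then by (1) the series
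$$ 1,\qquad \frac{f-a}{f(0)-a},\qquad \frac{f-b}{f(0)-b} $$
would be three distinct characters of the shuffle algebra lying in a two-dimensional space. But distinct characters are linearly independent. Finally, if $\tau(f)=0$ and $f$ omits $a$, then Theorem \ref{hadamard} shows that $f-a$ is constant.
\end{proof}

Part (1) cannot hold for all finite orders: $e^{z_1z_2}$ is zero-free and of order two, and it is not group-like.

\section{Appendix: type and length}

This appendix is used only to improve the length $2\sigma$ found in the proof of Theorem \ref{hadamard} to the exact value $\tau(f)$. For real paths, the problem of recovering length from the decay of the signature goes back to Hambly and Lyons \cite{HL}; see \cite{Medwed} for recent work. Here we need a statement for complex group-like series. The operators below delete letters at prescribed relative positions. The dual device, inserting letters in order to locate the derivative of a path, is due to Chang and Lyons \cite{CL}.

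\begin{prop}\label{length}
Let $f$ be entire and group-like, with $0<\tau(f)<\infty$. Then $f$ is the signature of a path in $\C^d$ of length at most $\tau(f)$.
\end{prop}

\begin{proof}
After rescaling the variables we may assume $\tau(f)=1$. Let $\mathcal E_n\subseteq F^2_d$ be the space of homogeneous polynomials of degree $n$. For a word $\alpha=j_1\cdots j_k$ and distinct positions $p=(p_1,\dots,p_k)$ in $\{1,\dots,n\}$, define a contraction $D^\alpha_p:\mathcal E_n\to\mathcal E_{n-k}$ as follows. If a word has the letter $j_l$ in position $p_l$ for every $l$, delete these letters. Send all other words to $0$. For a Riemann integrable function $\varphi$ on $[0,1]^k$ define a bounded operator on $F^2_d$ by
$$ D_\alpha(\varphi)|_{\mathcal E_n}:=\frac1{n^k}\sum_p\varphi(p/n)\,D^\alpha_p\qquad(n\geq k), $$
and by $0$ on $\mathcal E_n$ for $n<k$.

Let $\pi$ be the quotient map onto the Calkin algebra. The $\mathcal E_n$ are finite-dimensional, so an operator $D$ that lowers degrees by $k$ has $\|\pi D\|=\limsup_n\|D|_{\mathcal E_n}\|$. For a single position $p$ and $c\in\C^d$, the operator $\sum_jc_jD^j_p$ has norm $|c|$. Therefore
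\begin{equation}\label{calkin}
\|\pi D_\alpha(\varphi)\|\leq\int|\varphi|,\qquad \Big\|\sum_j\pi D_j(\varphi_j)\Big\|\leq\int_0^1\Big(\sum_j|\varphi_j|^2\Big)^{1/2}.
\end{equation}

Deleting at most $k$ letters from a word of length $n$ changes the relative position of any other letter by $O(k/n)$. Hence, by uniform continuity, for continuous $\varphi_1,\dots,\varphi_k$ on $[0,1]$,
\begin{equation}\label{product}
\pi D_{j_1}(\varphi_1)\cdots\pi D_{j_k}(\varphi_k)=\pi D_\alpha(\varphi_1\otimes\dots\otimes\varphi_k).
\end{equation}
The right side is unchanged when the pairs $(j_l,\varphi_l)$ are permuted. So the closed unital algebra $\mathcal B$ generated by the $\pi D_j(\varphi)$, with $\varphi$ continuous, is commutative. Sums of products of continuous functions are dense in $L^1([0,1]^k)$. By \eqref{calkin} and \eqref{product}, $\mathcal B$ therefore contains every $\pi D_\alpha(\varphi)$.

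Let $\Delta_\alpha:=D_\alpha(\varphi)$ with $\varphi$ the indicator of $\{t_1<\dots<t_k\}$, and put $\xi_n:=n!f^{(n)}$. The relations \eqref{shuffle} say that
$$ \Delta_\alpha\xi_n=\frac{n!}{n^k(n-k)!}\,f_\alpha\,\xi_{n-k}\qquad(n\geq k), $$
and the numerical factor tends to $1$ as $n\to\infty$. Fix $\epsilon>0$. Since $\limsup\|\xi_n\|_2^{1/n}=1$, the vectors $\sum_ne^{-\epsilon|n-N|}\xi_n$ belong to $F^2_d$. Let $\eta_N$ be their normalizations, and let $N\to\infty$ along a sequence on which $\|\xi_N\|_2\geq e^{-\epsilon N/2}$. For fixed $n\leq N$ we have $\|\eta_N^{(n)}\|_2\leq e^{\epsilon n-\epsilon N/2}\|\xi_n\|_2$, so $\eta_N\to0$ weakly. The weights at degrees $n$ and $n+k$ differ by a factor of at most $e^{k\epsilon}$. It follows that
\begin{equation}\label{eigen}
\limsup_N\|(\Delta_\alpha-f_\alpha)\eta_N\|_2\leq|f_\alpha|\big(e^{|\alpha|\epsilon}-1\big)\qquad\text{for every }\alpha\neq\emptyset .
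\end{equation}

We claim that the elements $\pi\Delta_\alpha-f_\alpha$ generate a proper ideal of $\mathcal B$. Otherwise $I-\sum_\alpha B_\alpha(\Delta_\alpha-f_\alpha)$ would be compact for finitely many bounded operators $B_\alpha$. Applying it to $\eta_N$ and using \eqref{eigen} would give $1\leq\sum_\alpha\|B_\alpha\||f_\alpha|(e^{|\alpha|\epsilon}-1)$, which fails for small $\epsilon$. So $\mathcal B$ has a character $\chi$ with $\chi(\pi\Delta_\alpha)=f_\alpha$ for all $\alpha\neq\emptyset$.

By the second estimate in \eqref{calkin}, there is a measurable $u:[0,1]\to\C^d$ with $|u|\leq1$ and $\chi(\pi D_j(\varphi))=\int\varphi u_j$. By \eqref{product} and the first estimate in \eqref{calkin},
$$ \chi(\pi D_\alpha(\varphi))=\int_{[0,1]^k}\varphi(t)\,u_{j_1}(t_1)\cdots u_{j_k}(t_k)\,dt $$
for every Riemann integrable $\varphi$. Taking the indicator of the simplex shows that $f=S(\gamma)$, where $\gamma'=u$.
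\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} A. Arias and G. Popescu, \emph{Factorization and reflexivity on Fock spaces}, Integral Equations Operator Theory 23 (1995), 268--286.

\bibitem{AMS} M. L. Augat, R. T. W. Martin and E. Shamovich, \emph{Rings of non-commutative functions and their fields of fractions}, arXiv:2509.21270.

\bibitem{Brodskii} M. S. Brodski\u{\i}, \emph{Triangular and Jordan representations of linear operators}, Transl. Math. Monogr. 32, Amer. Math. Soc., 1971.

\bibitem{CL} J. Chang and T. Lyons, \emph{Insertion algorithm for inverting the signature of a path}, preprint, 2019.

\bibitem{Chen} K.-T. Chen, \emph{Integration of paths, geometric invariants and a generalized Baker--Hausdorff formula}, Ann. of Math. 65 (1957), 163--178.

\bibitem{DP} K. R. Davidson and D. R. Pitts, \emph{Invariant subspaces and hyper-reflexivity for free semigroup algebras}, Proc. London Math. Soc. 78 (1999), 401--430.

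\bibitem{HL} B. Hambly and T. Lyons, \emph{Uniqueness for the signature of a path of bounded variation and the reduced path group}, Ann. of Math. 171 (2010), 109--167.

\bibitem{JM} M. T. Jury and R. T. W. Martin, \emph{Operators affiliated to the free shift on the free Hardy space}, arXiv:1807.08373.

\bibitem{JMS} M. T. Jury, R. T. W. Martin and E. Shamovich, \emph{Blaschke-singular-outer factorization of free non-commutative functions}, Adv. Math. 384 (2021); arXiv:2001.04496.

\bibitem{JMS-rat} M. T. Jury, R. T. W. Martin and E. Shamovich, \emph{Non-commutative rational functions in the full Fock space}, Trans. Amer. Math. Soc. 374 (2021); arXiv:2010.06585.

\bibitem{KS} P. Kumar and J. Sampat, \emph{Jordan jet theory: a spectral language for analytic zero-sets and factorization}, arXiv:2612.07345.

\bibitem{Lempert} L. Lempert, \emph{Noncommutative potential theory}, arXiv:1610.03523.

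\bibitem{Medwed} F. Medwed, \emph{Recovering the length of a path from its signature}, arXiv:2611.08030.

\bibitem{Pop-multi} G. Popescu, \emph{Multi-analytic operators on Fock spaces}, Math. Ann. 303 (1995), 31--46.

\bibitem{Pop-entropy} G. Popescu, \emph{Entropy and multivariable interpolation}, Mem. Amer. Math. Soc. 184 (2006).

\bibitem{Pop-holo} G. Popescu, \emph{Free holomorphic functions on the unit ball of $B(\mathcal H)^n$}, J. Funct. Anal. 241 (2006), 268--333.

\bibitem{Pop-holo2} G. Popescu, \emph{Free holomorphic functions on the unit ball of $B(\mathcal H)^n$. II}, J. Funct. Anal. 258 (2010); arXiv:0906.4334.

\bibitem{Potapov} V. P. Potapov, \emph{The multiplicative structure of $J$-contractive matrix functions}, Amer. Math. Soc. Transl. (2) 15 (1960), 131--243.

\bibitem{Ree} R. Ree, \emph{Lie elements and an algebra associated with shuffles}, Ann. of Math. 68 (1958), 210--220.

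\end{thebibliography}

\end{document}
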